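# Stability inequalities for all Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berenstein and Kapovich found the generalized triangle inequalities for finite dihedral groups. We find them for every finitely generated Coxeter group, using folded polygons in place of polygons in a building. The cone of side lengths is cut out by inequalities of Belkale–Kumar type, and its facets obey a Horn-type recursion. This settles the remaining finite types $H_3$ and $H_4$. It also proves the Brown–Kumar conjecture for every symmetrizable Kac–Moody algebra when the weights have finite stabilizers, and determines exactly when that conjecture holds as originally stated.

## 1. Introduction

### Previous results

For a finite Weyl group, the cone of side lengths of polygons in a Euclidean building is described by Schubert calculus. This is due to Klyachko [Kl], Berenstein–Sjamaar [BS] and Kapovich–Leeb–Millson [KLM]. Belkale and Kumar [BKu] reduced the list of inequalities, and Ressayre [R1] proved their list irredundant. Berenstein and Kapovich [BeK] treated the dihedral groups $I_2(n)$ by constructing special buildings. These methods do not reach $H_3$ and $H_4$, which have neither Lie groups nor thick buildings.

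For symmetrizable Kac–Moody algebras, Brown and Kumar [BrK] proved that the saturated tensor cone satisfies the Schubert inequalities. They conjectured that the Belkale–Kumar inequalities suffice, and proved this for two tensor factors in types $A_1^{(1)}$ and $A_2^{(2)}$. Ressayre [R3] proved it for two factors in untwisted affine type. Kumar and Ressayre [KR] showed that each conjectured inequality gives a facet, and record the general conjecture as open.

### Setting

Let $(W,S)$ be a Coxeter system with $S$ finite. It acts on a finite-dimensional real space $V$ by $s\lambda=\lambda-\langle\lambda,\alpha_s^\vee\rangle\alpha_s$. The $\alpha_s$ are linearly independent, and so are the $\alpha_s^\vee$. The matrix $\langle\alpha_t,\alpha_s^\vee\rangle$ is either a generalized Cartan matrix, or symmetric with entries $-2\cos(\pi/m_{st})$, any value $\le-2$ being allowed when $m_{st}=\infty$. For $J\subset S$, the action of $W_J$ on $V$ is again of this kind.

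We use the following notation.

- $V_0$ and $V_+$ are the span and the nonnegative span of the simple roots, and $\operatorname{ht}$ is the height on $V_0$.
- $\Phi^+$ is the set of positive (real) roots, $I(w)=\Phi^+\cap w(-\Phi^+)$, and $\epsilon(w)=(-1)^{\ell(w)}$.
- $\Delta$ is the closed dominant chamber and $\Delta^\circ$ its interior.
- $\rho\in V$ and $\omega_s\in V^*$ satisfy $\langle\rho,\alpha_s^\vee\rangle=1$ and $\langle\alpha_t,\omega_s\rangle=\delta_{st}$.
- $W^J$ is the set of minimal representatives of $W/W_J$.

Fix $m\ge2$ and put
$$E=\Big\{p=(\lambda_1,\dots,\lambda_m;\mu)\in V^{m+1}:\ \beta(p):=\sum\lambda_i-\mu\in V_0\Big\}.$$
Call $p$ *regular* if all its entries lie in $\Delta^\circ$.

A *path of shape* $\lambda\in\Delta$ moves successively with velocities $x_1\lambda,\dots,x_k\lambda$, where $x_1>\dots>x_k$ in the Bruhat order, for nonnegative times with sum $1$. These are the Lakshmibai–Seshadri paths of [Li], or the Hecke paths of [KM], without integrality conditions.

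**Definition.** The *polygon cone* $\mathcal P=\mathcal P(W)$ is the set of $p\in E\cap\Delta^{m+1}$ for which some concatenation of paths of shapes $\lambda_1,\dots,\lambda_m$ runs from $0$ to $\mu$ inside $\Delta$.

For finite Weyl groups and finite dihedral groups, this is the cone of side lengths $\lambda_1,\dots,\lambda_m,\mu^*=-w_\circ\mu$ of polygons in a thick Euclidean building (see §7).

When $\sum\ell(w_i)=\ell(v)$, let $c^v_{w_1\dots w_m}\in\mathbb R$ be the Schubert structure constant, recalled in §2. For finite $W$ it is that of the coinvariant algebra. In the Kac–Moody case it is that of $H^*(G/B)$.

A *datum* is a tuple $d=(J;w_1,\dots,w_m;v)$ with $J\subsetneq S$ and $w_i,v\in W^J$. Put $p^d=(w_1^{-1}\lambda_1,\dots,w_m^{-1}\lambda_m;v^{-1}\mu)$. We call $d$:

- *balanced* if $\sum_i|I(w_i^{-1})\cap O|=|I(v^{-1})\cap O|$ for every $W_J$-orbit $O\subset\Phi^+\setminus\Phi_J$ (this implies $\sum\ell(w_i)=\ell(v)$);
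- a *Horn datum* if $\sum\ell(w_i)=\ell(v)$ and $p^d\in\mathcal P(W_J)$ for some regular $p$;
- *maximal* if $J=S\setminus\{s\}$ for some $s$.

A maximal datum gives the inequality
$$\sum_i\langle\lambda_i,w_i\omega_s\rangle\ \ge\ \langle\mu,v\omega_s\rangle.\tag{1}$$

### New results

**Theorem A.** Let $p\in E\cap\Delta^{m+1}$, and suppose that each $\lambda_i$ has finite stabilizer in $W$. The following are equivalent.

- (a) $p\in\mathcal P$.
- (b) (1) holds for all $s\in S$ and all $w_i,v\in W$ with $\sum\ell(w_i)=\ell(v)$ and $c^v_{w_1\dots w_m}\neq0$.
- (c) (1) holds for all balanced maximal data with $c^v_{w_1\dots w_m}=1$.
- (d) (1) holds for all maximal Horn data.

Every Horn datum is balanced and has $c^v_{w_1\dots w_m}=1$. Every inequality in (d) defines a facet of $\mathcal P$. In particular, for finite $W$ the cone $\mathcal P$ is convex polyhedral and the system (d) is irredundant.

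For a symmetrizable Kac–Moody algebra, let $\Gamma$ be the set of dominant integral tuples with $L(N\mu)\subset L(N\lambda_1)\otimes\dots\otimes L(N\lambda_m)$ for some $N>0$. Suppose the algebra is indecomposable, $\beta(p)$ lies in the root lattice, and no $\lambda_i$ is $W$-invariant. Conjecture 1.2 of [BrK] asserts that then $p\in\Gamma$ if and only if (1) holds for all maximal data with coefficient $1$ in the deformed product $\odot_0$.

**Corollary B.** This equivalence holds for every symmetrizable Kac–Moody algebra and every $m\ge 2$ whenever the $\lambda_i$ have finite stabilizers. The conjecture as stated holds if and only if $W_J$ is finite for all $J\subsetneq S$. In particular it holds for all affine algebras, twisted or not, and for all algebras of rank two.

**Corollary C.** Let $W$ have type $I_2(n)$ ($n\ge3$), $H_3$ or $H_4$. Embed it in the standard way in the Weyl group $\tilde W$ of type $A_{n-1}$, $D_6$ or $E_8$ respectively, with reflection representations $V\subset\tilde V$. Then $\mathcal P(W)=\mathcal P(\tilde W)\cap V^{m+1}$.

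Thus the $H_4$ inequalities govern actual polygons in $E_8$ buildings. Likewise, the cone of [BeK] is a linear section of Horn's cone for Hermitian matrices.

### Method

We study a module of distributions on $E$ modelled on the Guillemin–Lerman–Sternberg formula [GLS]. A transport equation shows that their supports lie in $\mathcal P$, and wall crossing identifies the boundary of the union of the supports. The use of classes supported in a half-space is suggested by Tolman–Weitsman [TW]. Proposition 5 adapts the reflection principle used in [Li, BBO]. Ressayre [R2] gave cohomology-free recursions in types $A$, $B$ and $C$. We do not use positivity of the structure constants.

## 2. The nil-Hecke ring

Let $R=\operatorname{Sym}V_0$, and let $Q$ be obtained from $R$ by inverting the roots. For finite $\Sigma\subset\Phi^+$ put $\Pi_\Sigma=\prod_{\alpha\in\Sigma}\alpha$. A *lower set* is a subset of $W$ closed downwards in the Bruhat order. Put $I(\Omega)=\bigcup_{x\in\Omega}I(x)$.

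Identify $\sum\eta(x)x\in Q\rtimes W$ with the finitely supported function $\eta:W\to Q$. This ring acts on functions $W^k\to Q$ by
$$(yf)(x_1,\dots,x_k)=y\big(f(y^{-1}x_1,\dots,y^{-1}x_k)\big).$$
The nil-Hecke ring $\mathcal N$ is generated by $R$ and the $\partial_s=\alpha_s^{-1}(1-s)$. It contains $W$ and all $\partial_\alpha=\alpha^{-1}(1-s_\alpha)$.

We use the following standard identities; see [KK] and [Ku, Ch. XI]. Their proofs are algebraic and apply to every Coxeter group (cf. [BR]).

**(N1)** The products $\partial_w$ along reduced words form a left $R$-basis of $\mathcal N$. The function $\partial_w$ is supported on $\{x\le w\}$, and $\partial_w(w)=\epsilon(w)/\Pi_{I(w)}$.

**(N2)** Define $\xi^w$ by $x=\sum_w\epsilon(w)\xi^w(x)\partial_w$. Its values are homogeneous of degree $\ell(w)$, it is supported on $\{x\ge w\}$, and $\xi^w(w)=\Pi_{I(w)}$. Moreover $x(\xi^{w^{-1}}(x^{-1}))=\epsilon(w)\xi^w(x)$.

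**(N3)** $\partial_s\xi^w$ equals $\xi^{sw}$ if $sw<w$, and $0$ otherwise. Likewise $(\xi^w(xs)-\xi^w(x))/x\alpha_s$ equals $\xi^{ws}(x)$ if $ws<w$, and $0$ otherwise.

**(N4)** As operators on functions on $V^*$, for $\lambda\in V$,
$$\partial_x\lambda=(x\lambda)\partial_x+\sum_{\gamma>0,\ xs_\gamma\lessdot x}\langle\lambda,\gamma^\vee\rangle\,\partial_{xs_\gamma}.$$

An $R$-valued function on a subset of $W$ is *GKM* if $f(x)\equiv f(s_\alpha x)\pmod\alpha$ whenever both sides are defined. Let $\mathcal Z$ be the ring of GKM functions on $W$. It contains each $\xi^w$, since $x-s_\alpha x\in\alpha\mathcal N$.

If a GKM function on a lower set vanishes below $x$, its value at $x$ is divisible by $\Pi_{I(x)}$. Hence every GKM function on a lower set is a unique, possibly infinite, $R$-combination of the $\xi^w$ with $w$ in that set. In particular it extends to an element of $\mathcal Z$. The constant $c^v_{w_1\dots w_m}$ is the coefficient of $\xi^v$ in $\xi^{w_1}\cdots\xi^{w_m}$.

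The coefficient of $\partial_u$ in $\eta\in Q\rtimes W$ is $\epsilon(u)\sum_x\eta(x)\xi^u(x)$. So $\eta\in\mathcal N$ if and only if $\sum_x\eta(x)f(x)\in R$ for all $f\in\mathcal Z$. It follows that $\mathcal N$ is stable under pointwise multiplication by $\mathcal Z$.

**Lemma 1.** For every finite lower set $\Omega$, we have $\mathcal N|_\Omega=\bigcup_\Sigma(\epsilon\,\Pi_\Sigma^{-1}\mathcal Z)|_\Omega$.

*Proof.* Every $\eta\in\mathcal N$ satisfies:

$(*)$ for all $x$ and $\alpha$, neither $\alpha\eta(x)$ nor $\eta(x)+\eta(s_\alpha x)$ has a pole along $\alpha$.

Indeed, take a large finite lower set $\Omega'$, put $g=\Pi_{I(\Omega')\setminus\{\alpha\}}$, and pair $\eta$ with the GKM functions $\alpha g1_{\{x\}}$ and $g1_{\{x,s_\alpha x\}}$ on $\Omega'$. By $(*)$, the function $\epsilon\Pi_\Sigma\eta$ is GKM on $\Omega$ for large $\Sigma$. This gives one inclusion.

For the other, we first find $\eta_\Sigma\in\mathcal N$ with $\eta_\Sigma(e)=1/\Pi_\Sigma$. Put $\rho^\vee=\sum_s\omega_s$. For generic $\zeta\in V^*$, the line $\zeta+a\rho^\vee$ meets the hyperplanes $\gamma^\perp$, $\gamma\in\Sigma$, at distinct times $a$. Let $\eta_\Sigma$ be the product of the $\partial_\gamma$ in the order of these times. It suffices to show that no nonempty ordered subproduct $s_{\gamma_1}\cdots s_{\gamma_l}$ equals $e$.

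Let $a_1<\dots<a_l$ be the corresponding times. Put $\zeta_j=\zeta+a_j\rho^\vee$ and $y_j=s_{\gamma_1}\cdots s_{\gamma_j}$. Since $y_j\zeta_j=y_{j-1}\zeta_j$,
$$y_l\zeta_l-\zeta_1=\sum_{j<l}(a_{j+1}-a_j)\,y_j\rho^\vee .$$
If $y_l=e$, then $l\ge2$ and $\sum_{j<l}(a_{j+1}-a_j)(\rho^\vee-y_j\rho^\vee)=0$. This is impossible: each term is a nonnegative combination of simple coroots, and the first is nonzero.

Now let $\phi\in\epsilon\Pi_\Sigma^{-1}\mathcal Z$. It satisfies $(*)$. Enumerate $\Omega$ compatibly with the Bruhat order. Suppose that, after subtracting an element of $\mathcal N$, $\phi$ vanishes at the elements preceding $x$. By $(*)$, $\phi(x)$ has only simple poles, and none along $I(x)$. So $\phi(x)=g\,\Pi_{I(x)}/\Pi_{\Sigma'}$ for some $g\in R$ and finite $\Sigma'$. Subtract the pointwise product of $g\xi^x$ with $\eta_{\Sigma'}x$, and continue. ∎

Tensor products below denote spans of product functions on $W^m$. Put $\epsilon(x)=\prod\epsilon(x_i)$ for $x\in W^m$, and
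$$\mathcal A=\mathcal Z^{\otimes m},\qquad\mathcal H_\Sigma=\epsilon\,\Pi_\Sigma^{1-m}\mathcal A.$$
By (N3) and the Leibniz rule, $\mathcal A$ is stable under $\mathcal N$. For each $s$ it is generated over $R$ by $s$-invariant elements, since $2f=(f+sf)+\alpha_s\partial_sf$.

For $h\in\mathcal Z$ and $\eta\in\mathcal N^{\otimes m}$, define the pointwise finite sum
$$[h,\eta]=\sum_{y\in W}\epsilon(y)h(y)\,y\eta .$$

**Lemma 2.** The following spaces have the same restriction to each finite subset of $W^m$:

1. $\bigcup_\Sigma\mathcal H_\Sigma$;
2. $\epsilon\mathcal Z\otimes\mathcal N^{\otimes(m-1)}$;
3. the span of the $[h,e\otimes\eta]$ with $\eta\in\mathcal N^{\otimes(m-1)}$;
4. the span of all $[h,\eta]$.

*Proof.* Lemma 1 identifies the first two. For $\eta\in\mathcal N$ write $y\eta=\sum_uk_u(y)\partial_u$. Then $k_u\in\mathcal Z$, because $y\eta-s_\alpha y\eta\in\alpha\mathcal N$. It follows that $\eta=\sum_u\bar k_u(y)\,y\partial_u$, where $\bar k_u(y)=y(k_u(y^{-1}))$ is again GKM. For $y$ in a finite set, only finitely many $u$ occur.

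Since $[h,e\otimes\eta'](y,\cdot)=\epsilon(y)h(y)\,y\eta'$, the second expansion puts space 2 inside space 3. Space 3 lies in space 4.

By the first expansion, $[h,\eta_1\otimes\dots\otimes\eta_m]$ is, on a finite set, a finite sum of terms
$$\Big(\sum_y\epsilon(y)h'(y)y\Big)\eta_1\otimes\partial_{u_2}\otimes\dots\otimes\partial_{u_m},\qquad h'\in\mathcal Z.$$
Right multiplication by $\alpha\in V_0$ replaces $h'(y)$ by $h'(y)\,y\alpha$. Right multiplication by $\partial_s$ replaces it by $(h'(y)-h'(ys))/y\alpha_s$. Both functions lie in $\mathcal Z$, the second by (N3). So space 4 lies in space 2. ∎

Let $\mathcal H=\mathcal H(W)$ consist of the functions $W^m\to Q$ that agree on each finite set with an element of these spaces. It is an $\mathcal A$-module.

## 3. The distributions

Let $q=g/(\gamma_1\cdots\gamma_k)$ with $g\in R$ and $\gamma_j\in\Phi^+$. Push Lebesgue measure on $[0,\infty)^k$ forward to $V_0$ by $r\mapsto\sum r_j\gamma_j$, and apply the differential operator $g(\nabla)$. The resulting distribution $T_q$ depends only on $q$, and linearly. It is supported in the cone spanned by the $\gamma_j$, and $T_{\alpha q}=\nabla_\alpha T_q$. If $\Sigma$ contains the $\gamma_j$ and the simple roots, then $T_q$ is locally polynomial off the hyperplanes spanned by elements of $\Sigma$. See [BV] for these facts.

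For $x\in W^m$ put $x\lambda=\sum x_i\lambda_i$ and $b_x(p)=x\lambda-\mu\in V_0$. Let $E^\circ\subset E$ be the open set where all $\lambda_i\in\Delta^\circ$, with $\mu$ unrestricted. For $\theta:W^m\to Q$ define a distribution on $E^\circ$ by
$$D_\theta=\sum_{x\in W^m}T_{\theta(x)}\circ b_x.$$

To see that the sum is locally finite, call a finite lower set $\Omega$ *adapted* to $p$ if
$$\operatorname{ht}(\lambda_i-x\lambda_i)>\operatorname{ht}\beta(p)\quad\text{for all }i\text{ and all }x\notin\Omega.\tag{2}$$
Then $\operatorname{ht}b_x(p)<0$ for $x\notin\Omega^m$. For a reduced word $x=s_1\cdots s_l$,
$$\lambda-x\lambda=\sum_j\langle\lambda,\alpha_{s_j}^\vee\rangle\,s_1\cdots s_{j-1}\alpha_{s_j}.$$
Positive roots have height at least $1$. If $W_J$ is finite, a reduced word has boundedly many consecutive letters from $J$. So $\operatorname{ht}(\lambda-x\lambda)\to\infty$ as $\ell(x)\to\infty$, locally uniformly on dominant $\lambda$ with finite stabilizer.

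Hence, for tuples with such $\lambda_i$, condition (2) is open, and every compact set has a common adapted $\Omega$. Where $\Omega$ is adapted, $D_\theta$ depends only on $\theta|_{\Omega^m}$.

We may view $D_\theta$ as a family of distributions in $\mu$, continuous in $\lambda$. Multiplying $\theta$ by $\alpha\in V_0$ applies $-\nabla_\alpha$ in the variable $\mu$. So multiplication by $R$ does not enlarge supports. Let $W$ act on $E$ through $\mu$ alone.

**Lemma 3.** For $\eta\in\mathcal N^{\otimes m}$ and fixed $\lambda$, the distribution $D_\eta$ is supported in $\operatorname{conv}\{x\lambda:\eta(x)\ne0\}$ and has Laplace transform $\sum\eta(x)e^{x\lambda}$. For $\theta$ in $\mathcal N^{\otimes m}$ or in $\mathcal H$, we have $D_{y\theta}=yD_\theta$.

*Proof.* The ring $\mathcal N$ acts on compactly supported distributions on $\lambda_i+V_0$, with $\alpha$ acting as $-\nabla_\alpha$. Indeed, an $s$-odd one has a unique compactly supported primitive along $\alpha_s$.

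For $\eta=\bigotimes\eta_i$, the convolution $u$ of the $\eta_i\delta_{\lambda_i}$ has the stated Laplace transform. If a product of roots $g$ clears all denominators, then
$$gu=\sum_x(g\eta(x))\delta_{x\lambda}=gD_\eta.$$
Differentiation along a root is injective on distributions whose support has height bounded above, so $u=D_\eta$. It also preserves the convex hull of a compact support, which gives the support claim.

Equivariance follows from the Laplace transform. It extends to $\mathcal H$, because space 2 of Lemma 2 restricts on finite sets into $\mathcal N^{\otimes m}$. ∎

Define
$$\mathcal S=\mathcal S(W)=\{p\in E^\circ:\ \mu\in\Delta,\ p\in\operatorname{supp}D_\theta\text{ for some }\theta\in\mathcal H\}.$$

**Lemma 4.** Let $w_i\in W$ and $\sigma=\xi^{w_1^{-1}}\otimes\dots\otimes\xi^{w_m^{-1}}$, and let $\omega\in V^*$ be dominant. For all $u\in W$ and $\theta\in\mathcal H$, the distribution $D_{(\partial_u\sigma)\theta}$ vanishes on
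$$U_u=\Big\{p\in E^\circ:\langle\mu,y\omega\rangle>\sum\langle\lambda_i,w_i\omega\rangle\text{ for all }y\le u\Big\}.$$
If $\ell(v)=\sum\ell(w_i)$, then $\partial_v\sigma$ is the constant $c^v_{w_1\dots w_m}$.

*Proof.* If $\sigma(x)\ne0$, then $x_i\ge w_i^{-1}$, so $\langle x\lambda,\omega\rangle\le\sum\langle\lambda_i,w_i\omega\rangle$. On $U_e$ this gives $b_x\notin V_+$, which proves the case $u=e$.

Assume the claim for $u$, and let $su>u$. The set $U_{su}=U_u\cap sU_u$ is convex and $s$-stable. It suffices to treat $\theta\in\mathcal H_\Sigma$, where $\alpha_s\in\Sigma$ and $\Sigma\setminus\{\alpha_s\}$ is $s$-stable. Then $\epsilon\Pi_\Sigma^{1-m}$ is $s$-odd, so we may assume $s\theta=-\theta$.

Put $f=\partial_u\sigma$ and $\phi=(\partial_sf)\theta$. Then $s\phi=-\phi$ and $\alpha_s\phi=f\theta+s(f\theta)$. On $U_{su}$, therefore, $D_\phi$ is $s$-odd and constant along $\alpha_s$. Hence it is zero there.

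Finally, $\partial_v\sigma\in\mathcal A$ has degree $0$, so it is constant. By (N2), its value at $(e,\dots,e)$ is $\epsilon(v)\sum_y\partial_v(y)\prod_i\xi^{w_i}(y)=c^v_{w_1\dots w_m}$. ∎

For $\mu\in\Delta$ and $y\le v$ we have $\langle\mu,y\omega\rangle\ge\langle\mu,v\omega\rangle$. Thus Lemma 4 gives:
$$\text{every point of }\mathcal S\text{ satisfies (b).}\tag{3}$$

## 4. Paths and supports

**Proposition 5.** Every $p\in\mathcal P$ satisfies (b).

*Proof.* If $c^v_{w_1\dots w_m}\ne0$, then $c^u_{w_1\dots w_{m-1}}c^v_{uw_m}\neq0$ for some $u$ of length $\ell(v)-\ell(w_m)$. Cutting the concatenation before its last path and adding two inequalities reduces us to $m=2$.

The first path is straight, since its initial velocity is dominant. Replace $\lambda_1,\lambda_2$ by $\lambda_1+\kappa\rho,\lambda_2+\kappa^2\rho$ for small $\kappa>0$, keeping the chain and times of the second path. By continuity of the inequalities, we may thus assume that $p$ is regular and that the second path lies in $\Delta^\circ$. By (3), it suffices to show $p\in\mathcal S$.

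For $x\in W$ and $\tau>0$, define a measure $M_{x,\tau}$ on paths of duration $\tau$ as follows. Sum over the saturated chains $x=x_0\gtrdot\dots\gtrdot x_l=e$, writing $x_j=x_{j-1}s_{\gamma_j}$ with $\gamma_j>0$. The velocities are the $x_j\lambda_2$. The switching times carry Lebesgue measure multiplied by $\prod_j\langle\lambda_2,\gamma_j^\vee\rangle>0$.

The distribution of the displacement has Laplace transform $\partial_xe^{\tau\lambda_2}$. Indeed, by (N4), both functions solve
$$F_x'=(x\lambda_2)F_x+\sum_{xs_\gamma\lessdot x}\langle\lambda_2,\gamma^\vee\rangle F_{xs_\gamma},\qquad F_x(0)=\delta_{x,e}.$$
In particular, this distribution is $s$-invariant if $sx<x$.

Let $x$ be the top of the chain of our second path. By Lemma 3, $D_{e\otimes\partial_x}$ at the given $\lambda$ is the endpoint measure of $M_{x,1}$ for paths starting at $\lambda_1$.

Stop these paths when they first reach $\partial\Delta$, say at time $\tau$ on the wall of $s$. Outside a null set, $\tau$ is not a switching time. The current velocity $x'\lambda_2$ points outwards, so $sx'<x'$. By Fubini, the rest of the path is distributed as $M_{x',1-\tau}$. The stopped paths therefore contribute a sum of measures, each invariant under a simple reflection.

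These contributions cancel in the locally finite sum $D_{[1,e\otimes\partial_x]}=\sum_y\epsilon(y)\,yD_{e\otimes\partial_x}$. On $\Delta^\circ$, this sum is thus the endpoint measure of the paths that stay in $\Delta^\circ$. Our path is such a path. It lies in the support of $M_{x,1}$, since its chain refines to a saturated chain ending at $e$. Hence $p\in\mathcal S$. ∎

For finite $G\subset W$, let $\mathcal P_G\subset\mathcal P$ be the set of tuples realized with all chains in $G$. It is closed, since the times range over finitely many compact simplices.

**Proposition 6.** Fix $\theta=[h,e\otimes\eta]$ and a finite lower set $\Omega$. There is a finite $G$ with the following property: if $p\in\operatorname{supp}D_\theta$, $\mu\in\Delta$, and $\Omega$ is adapted to $p$, then $p\in\mathcal P_G$. In particular, $\mathcal S\subset\mathcal P$.

*Proof.* Put $\theta^0=[1,e\otimes\eta]$ and $\mathcal M=\mathcal A\theta^0\subset\mathcal H$. Then $\theta=h(x_1)\theta^0\in\mathcal M$, and $s\theta^0=-\theta^0$ for all $s$.

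Let $\mathcal O\subset E^\circ$ be the open set where (2) holds for $i=1$. Choose a finite lower set $G$ with $\operatorname{supp}\theta^0\cap\{x_1\in\Omega\}\subset G^m$. For $\phi\in\mathcal M$, the restriction of $D_\phi$ to $\mathcal O$ depends only on $\phi|_{G^m}$.

Fix $i\ge2$. Let $Z_u$ be the union of the supports in $\mathcal O$ of the $D_\phi$ with $\phi\in\xi^u(x_i)\mathcal M$. It is closed in $\mathcal O$, because the restriction of this module to $G^m$ is finitely generated over $R$. It is empty unless $u\in G$. The set $Z_e$ contains every $Z_u$ and does not depend on $i$. Put $Z_{>u}=\bigcup_{u'>u}Z_{u'}$.

Consider the vector field $Y_u=(0,\dots,\lambda_i,\dots,0;u\lambda_i)$ on $E^\circ$.

*Claim 1. If $\phi\in\xi^u(x_i)\mathcal M$, then $Y_uD_\phi=0$ on $\mathcal O\setminus Z_{>u}$.*

We have $Y_ub_x=x_i\lambda_i-u\lambda_i$. Write $\lambda_i=\sum_k\lambda_i^ke_k$ in a basis of $V$. Then
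$$Y_uD_\phi=\sum_k\lambda_i^k\,D_{g_k(x_i)\phi},\qquad g_k(x)=xe_k-ue_k.$$
The function $g_k\xi^u\in\mathcal Z$ is homogeneous and supported on $\{x>u\}$. So it is a finite combination of the $\xi^{u'}$ with $u'>u$. This proves Claim 1.

*Claim 2. If a point of $Z_u\setminus Z_{>u}$ has $\langle\mu,\alpha_s^\vee\rangle=0$, then $su<u$.*

Suppose $su>u$. Then $\xi^u$ is $s$-invariant, so $\xi^u(x_i)\mathcal M$ is generated over $R$ by $s$-odd functions $\phi$. Near the point, $D_\phi$ is $s$-odd and killed by $Y_u$. It is therefore killed by the reflected field $Y_{su}$, and so by
$$Y_u-Y_{su}=\langle u\lambda_i,\alpha_s^\vee\rangle\nabla_{\alpha_s}.$$
The coefficient is nonzero. So $D_\phi$ is odd and constant along $\alpha_s$, and vanishes near the point. This contradicts membership in $Z_u$ and proves Claim 2.

Start at $p\in Z_e$ with $i=m$, and choose $u$ maximal with $p\in Z_u$. Follow $Y_u$ backwards. The $i$-th entry becomes $\tau\lambda_i$, with $\tau$ decreasing from $1$, and $d\mu/d\tau=u\lambda_i$. We remain in $\mathcal O$, since $\operatorname{ht}\beta$ does not increase.

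Until we meet $Z_{>u}$, Claim 1 keeps us in $Z_u$. Claim 2 keeps $\mu$ in $\Delta$, because $-u\lambda_i$ points strictly inwards at every wall encountered. On meeting $Z_{>u}$, replace $u$ by a maximal $u'>u$ whose set contains the current point, and continue. There are finitely many switches. Stop at $\tau=\kappa>0$, and repeat for $i=m-1,\dots,2$.

Read forwards, this gives a concatenation in $\Delta$ from some $\mu_\kappa$ to $\mu$. Its pieces have shapes $\lambda_2,\dots,\lambda_m$, decreasing chains in $G$, and duration $1-\kappa$ each. Moreover $(\lambda_1,\kappa\lambda_2,\dots,\kappa\lambda_m;\mu_\kappa)\in Z_e$.

The part of any $\phi\in\mathcal M$ with fixed $x_1$ lies in $\mathcal N^{\otimes m}$. So Lemma 3 gives $\mu_\kappa=x_1\lambda_1+O(\kappa)$ for some $x_1\in\Omega$. Let $\kappa\to0$ along a sequence on which $x_1$ and the chains are constant and the times converge. The limiting concatenation starts at $x_1\lambda_1\in\Delta$, that is, at $\lambda_1$. Prefixing the segment $[0,\lambda_1]$ gives $p\in\mathcal P_G$.

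The last assertion follows from Lemma 2. ∎

## 5. Passing to a parabolic subgroup

**Lemma 7.** Let $d$ be a datum with $p^d\in\mathcal P(W_J)$ for some regular $p$. Then for every $W_J$-orbit $O\subset\Phi^+\setminus\Phi_J$,
$$|I(v^{-1})\cap O|\le\sum_i|I(w_i^{-1})\cap O|.$$

*Proof.* Put $N(\nu)=\{\gamma\in O:\langle\nu,\gamma^\vee\rangle<0\}$. Then $N(w_i^{-1}\lambda_i)=I(w_i^{-1})\cap O$, and similarly for $v^{-1}\mu$.

Let the $i$-th path realizing $p^d$ have vertices $\nu_0,\dots,\nu_k$ and velocities $u_1,\dots,u_k$. After inserting pieces of duration zero, we may assume that $u_{j+1}=s_\alpha u_j$ for some $\alpha\in\Phi_J^+$ with $\langle u_{j+1},\alpha^\vee\rangle\ge0$. Clearly $N(\nu_j)\subset N(\nu_{j-1})\cup N(u_j)$. We claim that also
$$|N(\nu_j)\cup N(u_{j+1})|\le|N(\nu_j)\cup N(u_j)|.$$

Consider an $s_\alpha$-orbit $\{\gamma,s_\alpha\gamma\}\subset O$ with $\langle\alpha,\gamma^\vee\rangle\ge0$. Both $\nu_j$ and $u_{j+1}$ are nonnegative on $\alpha^\vee$. So each of $N(\nu_j)$ and $N(u_{j+1})$ contains $s_\alpha\gamma$ if it contains $\gamma$. Their intersections with the orbit are therefore nested. Also, $N(u_j)$ and $N(u_{j+1})$ meet the orbit in equally many elements. Summing over these orbits proves the claim.

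It follows that $|N(\nu_k)|\le|N(\nu_0)|+|N(w_i^{-1}\lambda_i)|$. Add these inequalities over $i$. ∎

### Blocks

Let $\zeta\in V^*$, and let $H$ be the span of the roots orthogonal to $\zeta$. A *block* is a product $X=X_1\times\dots\times X_m$ of cosets $\operatorname{Stab}_W(\zeta)x_i$. We use two cases:

- $H$ is a hyperplane of $V_0$;
- $X$ is the *block of a datum*: $\zeta=v\omega$ with $\omega=\sum_{s\notin J}\omega_s$, and $X_i=vW_Jw_i^{-1}$.

In both cases $b_x$ modulo $H$ is independent of $x\in X$. Choose a complement $H'$ to $H$ in $V_0$, and write $b_x=b_x'+b''$ accordingly. Define $Q_H$ and $T^H$ as before, using $H$ and $\Phi^+\cap H$, with compatible Lebesgue measures.

Fix a finite lower set $\Omega$. For $\vartheta:X\cap\Omega^m\to Q_H$, extended by zero, put
$$D^H_\vartheta=\sum_xT^H_{\vartheta(x)}\circ b'_x.$$
This is invariant under translation of $\mu$ by $H'$, and
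$$D_{g\vartheta}=D^H_\vartheta\cdot(g(\nabla)\delta_0)(b'')\qquad(g\in\operatorname{Sym}H').\tag{4}$$

For finite $\Sigma\subset\Phi^+\cap H$, let $\mathcal H_{X,\Sigma}$ be spanned by the functions $\epsilon\Pi_\Sigma^{1-m}f_1\otimes\dots\otimes f_m$, where each $f_i:X_i\cap\Omega\to\operatorname{Sym}H$ is GKM. For $x\in X_i$, we have $s_\alpha x\in X_i$ exactly when $\alpha\in H$. So $\Pi_{I(\Omega)\setminus H}f_i$, extended by zero, is GKM on $\Omega$. Hence
$$\pi\,\mathcal H_{X,\Sigma}\subset\mathcal H_\Sigma|_{\Omega^m},\qquad\text{where }\pi=\Pi_{I(\Omega)\setminus H}^{\,m}.\tag{5}$$

For the block of a datum, write its elements as $vaw^{-1}=(va_iw_i^{-1})_i$ with $a\in W_J^m$. Both $v$ and $w_i$ map $\Phi_J^+$ into $\Phi^+$. So $\{a\in W_J:vaw_i^{-1}\in\Omega\}$ is a lower set. The formula
$$\vartheta(vaw^{-1})=v(\vartheta^J(a))$$
therefore identifies $\bigcup_\Sigma\mathcal H_{X,\Sigma}$ with the restriction of $\mathcal H(W_J)$ to the product of these lower sets.

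The map $p\mapsto p^d$ identifies $\{b''=0\}$ with $E(W_J)$, and $b_{vaw^{-1}}(p)=v\,b_a(p^d)$. Suppose $p$ is regular, $b''(p)=0$, and $\Omega$ is adapted to $p$. The terms of $D_{\vartheta^J}$ with $vaw^{-1}\notin\Omega^m$ vanish near $p^d$, because $v\Phi_J^+\subset\Phi^+$. Thus
$$p\in\operatorname{supp}D^H_\vartheta\iff p^d\in\operatorname{supp}D_{\vartheta^J}.\tag{6}$$

Finally, each $\xi^{w_i^{-1}}$ is $W_J$-invariant by (N3). So the function $\sigma$ of Lemma 4 satisfies
$$(v\sigma)(vaw^{-1})=\prod_iva_i\big(\Pi_{I(w_i^{-1})}\big).\tag{7}$$

Call a datum *essential* if $\sum\ell(w_i)\le\ell(v)$ and $p^d\in\mathcal S(W_J)$ for some regular $p$.

**Proposition 8.** An essential datum is a balanced Horn datum with $c^v_{w_1\dots w_m}=1$. Every regular $p$ with $p^d\in\mathcal S(W_J)$ lies in $\mathcal S(W)$.

*Proof.* By Proposition 6 for $W_J$, Lemma 7 applies. Summing over the orbits shows that all its inequalities are equalities. So $d$ is a balanced Horn datum.

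Take a regular $p$ with $p^d\in\mathcal S(W_J)$, and an adapted $\Omega$. By (6), $p\in\operatorname{supp}D^H_\vartheta$ for some $\vartheta\in\mathcal H_{X,\Sigma}$.

Let $f:X\to R$ have homogeneous values of one degree, all congruent modulo $H$ to the same $\bar f\in\operatorname{Sym}H'$. Write $\bar\pi\neq0$ for the reduction of $\pi$. If $\bar f\ne0$, then by (4) the part of $D_{f\pi\vartheta}$ of highest transversal order is $D^H_\vartheta\cdot((\bar f\bar\pi)(\nabla)\delta_0)(b'')$. Consequently
$$\bar f\ne0\ \Longrightarrow\ p\in\operatorname{supp}D_{f\pi\vartheta}.\tag{8}$$
Taking $f=1$ and using (5) gives $p\in\mathcal S(W)$.

Put $c=c^v_{w_1\dots w_m}$. Note that $\epsilon(v)\Pi_{I(v)}=v(\Pi_{I(v^{-1})})$. By (N2) and Lemma 4,
$$f:=v\sigma-c\,v(\Pi_{I(v^{-1})})=\sum_{u<v}\epsilon(u)\xi^u(v)\,\partial_u\sigma.$$
Since $\mu$ is regular and $v\in W^J$, every $y<v$ satisfies
$$\langle\mu,y\omega\rangle>\langle\mu,v\omega\rangle=\sum\langle\lambda_i,w_i\omega\rangle.$$
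So $p\in U_u$ for all $u<v$. By Lemma 4 and (5), $D_{f\pi\vartheta}$ vanishes near $p$.

Roots in one $W_J$-orbit are congruent modulo the span of $\Phi_J$. By (7) and balancedness, $f\equiv(1-c)\,v(\Pi_{I(v^{-1})})$ modulo $H$ on $X$. The second factor is nonzero modulo $H$, so (8) forces $c=1$. ∎

## 6. Wall crossing

Let $H=\zeta^\perp\cap V_0$ be a hyperplane spanned by roots. Choose $z\in V_0$ with $\langle z,\zeta\rangle=1$, and take $H'=\mathbb Rz$. Every $q\in Q$ has a Laurent expansion $q=\sum_kq_kz^{-k-1}$ at $z=\infty$, with $q_k\in Q_H$. Put $\chi_k(t)=t_+^k/k!$ for $k\ge0$, and $\chi_k=\delta_0^{(-k-1)}$ for $k<0$.

The next lemma is a form of the jump formula of [BV].

**Lemma 9.** Near a point of $H$ lying on no other hyperplane spanned by roots,
$$T_q(b'+tz)=\text{a polynomial}+\sum_kT^H_{q_k}(b')\chi_k(t).$$
The $T^H_{q_k}$ are polynomials there, and only finitely many are nonzero.

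*Proof.* The point lies on no proper root-spanned subspace of $H$, so the $T^H_{q_k}$ are polynomial on a common neighbourhood. For homogeneous $q$, their degrees of homogeneity tend to $-\infty$. So almost all vanish there.

The formula is exact for $q\in Q_H[z]$. Both $T_q$ and the sum turn multiplication by $\gamma$ into $\nabla_\gamma$. Suppose the formula holds for $\gamma q$, where $\gamma\notin H$ is a root. Then the difference between $T_q$ and its sum has polynomial derivative along $\gamma$. After subtracting a polynomial, it is constant along $\gamma$. It is polynomial for $t<0$, hence polynomial near the point. Induction on the denominator finishes the proof. ∎

**Proposition 10.** Let $p$ be as in Theorem A, and suppose it satisfies (1) for all essential maximal data. Then $p\in\mathcal P$. If moreover $p\in E^\circ$, then $p\in\mathcal S$.

*Proof.* We may assume $S\ne\emptyset$. For small $\kappa>0$, take a small closed ball $B\subset E$ around $(\rho,\dots,\rho;m\rho-\kappa\sum\alpha_s)$. Its points are regular, and $\{e\}$ is adapted to them. If $\Sigma$ contains the simple roots and $\theta=\epsilon\Pi_\Sigma^{1-m}$, then $D_\theta=T_{\Pi_\Sigma^{1-m}}\circ\beta>0$ on $B$. Hence $B\subset\mathcal S$.

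Let $K=\operatorname{conv}(B\cup\{p\})$. By (3) and Proposition 8, the inequalities of the essential maximal data hold on $B$, hence on $K$. They hold strictly on its interior $K^\circ$, which consists of regular points. Fix $\Omega$ adapted to all of $K$, and put $N=m|I(\Omega)|$. From now on, $\Sigma$ ranges over finite sets containing $I(y)$ for all $y$ with $\ell(y)\le N+1$.

A *wall* is a hyperplane $\{t=0\}\subset E$, where $t=\langle b_x(\cdot),\zeta\rangle$, $x\in\Omega^m$, and $H=\zeta^\perp\cap V_0$ is a hyperplane spanned by roots. There are countably many walls. Since
$$t=\langle\beta,\zeta\rangle+\sum_i\langle\lambda_i,x_i^{-1}\zeta-\zeta\rangle,$$
the wall determines $H$ and the block $X$ containing $x$.

Let $p_0\in K^\circ$ lie on exactly one wall, and let $\theta:W^m\to Q$ be any function. Expand $\theta|_{X\cap\Omega^m}=\sum_k\theta_kz^{-k-1}$. By Lemma 9, $D_\theta$ is polynomial on each side of the wall near $p_0$, and the difference of the two polynomials is
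$$\sum_{k\ge0}D^H_{\theta_k}\,t^k/k!.\tag{9}$$
The coefficients $D^H_{\theta_k}$ are invariant under translation of $\mu$ by $z$. So (9) vanishes only if they all do. This gives the following test.

> **(T)** Suppose $D^H_\vartheta\neq0$ near $p_0$. Suppose that on $X\cap\Omega^m$ we have $\theta=C\vartheta z^{-n}+{}$lower powers of $z$, with $C\in\mathbb R\setminus\{0\}$. If $D_\theta$ vanishes near $p_0$ on both open sides of the wall, then $n\le0$.

The finitely many walls with $H$ spanned by elements of $\Sigma$ cut $K^\circ$ into chambers. On each chamber, every $D_\theta$ with $\theta\in\mathcal H_\Sigma$ is a polynomial. Let $K_\Sigma$ be the closure in $K^\circ$ of the union of the chambers on which one of these polynomials is nonzero. It is nonempty and increases with $\Sigma$. We shall show that $K_\Sigma=K^\circ$ for some $\Sigma$.

**Step 1: only finitely many walls can bound the sets $K_\Sigma$.**

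Take a boundary facet of $K_\Sigma$ in $K^\circ$, and a point $p_0$ of it lying on only one wall. Choose the sign of $\zeta$ so that $K_\Sigma$ is locally $\{t\ge0\}$.

For some $\theta\in\mathcal H_\Sigma$ the jump (9) is nonzero. So some coefficient $\vartheta=\theta_k$ has $D^H_\vartheta\ne0$ near $p_0$. Taking coefficients in $z$ preserves congruences modulo roots in $H$. Hence $\vartheta\in\mathcal H_{X,\Sigma\cap H}$.

Let $\Sigma^-=\{\alpha\in\Sigma:\langle\alpha,\zeta\rangle<0\}$, and put $\theta'=\pi\vartheta/\Pi_{\Sigma^-}$. By (5), and since $m\ge2$, this function lies in $\mathcal H_\Sigma|_{\Omega^m}$. So $D_{\theta'}=0$ near $p_0$ for $t<0$. Every root in its denominators is nonpositive on $\zeta$, so $D_{\theta'}=0$ for $t>0$ as well. By (T),
$$|\Sigma^-|\le\deg\pi\le N.$$

Start from $y=e$. As long as some $s$ has $\langle y\alpha_s,\zeta\rangle<0$, replace $y$ by $ys$. Each step adds the root $y\alpha_s$ to $I(y)$, and $\zeta$ stays negative on $I(y)$. By the choice of $\Sigma$, the process stops within $N$ steps, at an element $v$ with $v^{-1}\zeta$ dominant.

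Since $H$ is a hyperplane spanned by roots, $v^{-1}\zeta$ vanishes on all simple roots but one. We may therefore take $\zeta=v\omega_s$, with $J=S\setminus\{s\}$, $v\in W^J$ and $\ell(v)\le N$. Then $X$ is the block of a maximal datum $d$, and $t\ge0$ is its inequality (1).

Only finitely many walls arise in this way, independently of $\Sigma$. Thus $K_\Sigma$ takes finitely many values. Fix $\Sigma$ for which it is largest.

**Step 2: for this $\Sigma$, the datum of any boundary facet is essential.**

Keep $p_0$, $\vartheta$ and $d$ from Step 1, and write $\omega=\omega_s$. By maximality of $K_\Sigma$, for every $\theta\in\mathcal H$ the distribution $D_\theta$ vanishes near $p_0$ on the side $t<0$. By (6), $p_0^d\in\mathcal S(W_J)$. It remains to show that $n:=\sum\ell(w_i)-\ell(v)\le0$.

By Lemma 2 for $W_J$, the function $\vartheta^J$ is the restriction of a finite sum of terms $[h,\eta_1\otimes\dots\otimes\eta_m]$ formed in $W_J$. We may replace it by one term for which $D^H_\vartheta$ is still nonzero near $p_0$. Extend $h$ to $\tilde h\in\mathcal Z$, and put
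$$h'=\xi^v\cdot v\tilde h,\qquad\eta'=\bigotimes_i\eta_i\partial_{w_i^{-1}}.$$
Then $[h',\eta']\in\mathcal H$. The function $h'$ is supported on $\{y\ge v\}$. By (N3), $h'(va)=\Pi_{I(v)}\,v(h(a))$ for $a\in W_J$.

If $\eta'(x)\neq0$, then $x_i\in W_Ju_i^{-1}$ for some $u_i\le w_i$. So $\langle x\lambda,\omega\rangle\ge\sum\langle\lambda_i,w_i\omega\rangle$. By Lemma 3, $D_{h'(y)y\eta'}$ is supported where
$$\langle\mu,y\omega\rangle\ge\sum\langle\lambda_i,w_i\omega\rangle.\tag{10}$$
For $y\ge v$ outside $vW_J$, condition (10) fails at $p_0$, because $\langle\mu,y\omega\rangle<\langle\mu,v\omega\rangle$ there. For $y\in vW_J$, it says $t\le0$.

Only finitely many $y$ contribute on $\Omega^m$. Hence
$$\theta''=\sum_{y\in vW_J}\epsilon(y)h'(y)\,y\eta'$$
has the same distribution near $p_0$ as $[h',\eta']$. This distribution vanishes for $t>0$ by (10), and for $t<0$ because $[h',\eta']\in\mathcal H$.

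By (N1) and the minimality of $w_i$, for $a\in W_J$ we have
$$(\eta_i\partial_{w_i^{-1}})(aw_i^{-1})=\epsilon(w_i)\,\eta_i(a)\big/a\big(\Pi_{I(w_i^{-1})}\big).$$
Substituting, we obtain on $X\cap\Omega^m$
$$\theta''(vaw^{-1})=\pm\,\vartheta(vaw^{-1})\,\frac{\Pi_{I(v)}}{\prod_iva_i\big(\Pi_{I(w_i^{-1})}\big)},$$
with a sign independent of $a\in W_J^m$. No root in this fraction lies in $H$, and $\langle va_i\gamma,\zeta\rangle=\langle\gamma,\omega\rangle$ is independent of $a_i$. So the fraction is $Cz^{-n}+{}$lower powers, for a constant $C\ne0$. By (T), $n\le0$.

**Step 3: conclusion.**

The inequalities of essential maximal data are strict on $K^\circ$. By Step 2, $K_\Sigma$ has no boundary facet in $K^\circ$. So $K_\Sigma=K^\circ$.

The $R$-module $\mathcal H_\Sigma|_{\Omega^m}$ is finitely generated. By Lemma 2, $K^\circ$ is therefore covered by the supports of finitely many distributions $D_{[h_j,e\otimes\eta_j]}$. Proposition 6 gives $K^\circ\subset\mathcal P_G$ for a single finite $G$. Since $\mathcal P_G$ is closed, $p\in\mathcal P_G$. The finitely many supports are closed in $E^\circ$, so $p\in\mathcal S$ if $p\in E^\circ$. ∎

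## 7. Proofs of the main results

### Proof of Theorem A

Proposition 5 gives (a)⇒(b), and (b)⇒(c) is trivial. By Proposition 8, each of (c) and (d) includes the inequalities of all essential maximal data. So each implies (a), by Proposition 10.

Propositions 5, 6, 8 and 10 also give $\mathcal S=\mathcal P\cap E^\circ$. Applying this to $W_J$ shows that every Horn datum is essential. It is therefore balanced with structure constant $1$. In particular (c)⇒(d).

The regular points of $\mathcal P(W_J)$ form a convex set, by the equivalence just proved. This set has nonempty interior in $E(W_J)$, as the ball $B$ shows. So for a maximal Horn datum $d$, the hyperplane where (1) is an equality contains a nonempty open set of regular $p$ with $p^d\in\mathcal S(W_J)$. These points lie in $\mathcal P$, by Propositions 8 and 6. Thus $d$ defines a facet, and this facet is not a chamber wall.

Finally, distinct maximal data define distinct half-spaces, since the half-space determines the ray of $v\omega_s|_{V_0}$ and the block. ∎

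**Rank two.** Let $W=I_2(n)$ with $n\ge3$, and let $|J|=1$. List $\Phi^+\setminus\Phi_J=\{\gamma_1,\dots,\gamma_{n-1}\}$ in angular order, starting with the simple root. The $W_J$-orbits are the sets $\{\gamma_j,\gamma_{n-j}\}$, and $I(w^{-1})=\{\gamma_1,\dots,\gamma_{\ell(w)}\}$ for $w\in W^J$.

The condition $\sum\ell(w_i)=\ell(v)$ and balancedness on $\{\gamma_1,\gamma_{n-1}\}$ leave two cases:

- one $w_i$ equals $v$ and the others equal $e$;
- exactly two $w_i$ differ from $e$, and their lengths add up to $\ell(v)=n-1$.

Both are balanced and have structure constant $1$, the second by Poincaré duality. With $\lambda_{m+1}=\mu^*$, they give exactly the weak triangle inequalities of [BeK, Theorem 1.1]. By that theorem, $\mathcal P(I_2(n))$ is the polygon cone of a thick building.

### Proof of Corollary B

By Littelmann's rule [Li], $L(\mu)\subset\bigotimes L(\lambda_i)$ if and only if some concatenation of Lakshmibai–Seshadri paths of shapes $\lambda_i$ runs from $0$ to $\mu$ in $\Delta$. Hence $\Gamma\subset\mathcal P$.

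Conversely, let $p\in\mathcal P$ be integral. For fixed chains, the conditions on the times are rational and linear, so they have a rational solution. If $N$ clears its denominators, the same chains and times give Lakshmibai–Seshadri paths of shapes $N\lambda_i$. So $\Gamma$ is the set of integral points of $\mathcal P$. (For finite Weyl groups, this also identifies $\mathcal P$ with the polygon cone of [KLM].)

The coefficient in the deformed product of [BrK, §7] equals $c^v_{w_1\dots w_m}$ if
$$\sum_i\langle\rho-w_i^{-1}\rho,\omega_s\rangle=\langle\rho-v^{-1}\rho,\omega_s\rangle,$$
and is zero otherwise. Since $\rho-w^{-1}\rho=\sum_{\gamma\in I(w^{-1})}\gamma$, balanced data satisfy this equation. So the Brown–Kumar list contains (c) and is contained in (b). This proves the first assertion.

If every proper $W_J$ is finite, then every non-invariant dominant weight has finite stabilizer. So the conjecture holds as stated.

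Otherwise, choose a connected $J\subsetneq S$ of infinite type. By [Ka, Theorem 4.3], there is a nonzero $\beta\in\sum_{s\in J}\mathbb Z_{\ge0}\alpha_s$ with $-\beta$ dominant. Let $\lambda$ be dominant integral with stabilizer $W_J$. Put $\lambda_i=\lambda$ and $\mu=m\lambda-\beta$. These weights are dominant and not $W$-invariant.

If $c^v_{w_1\dots w_m}\ne0$, then $w_i\le v$ for all $i$. Also $v^{-1}\beta\in\beta+V_+$. Thus
$$\sum_i\langle\lambda,w_i\omega_s\rangle-\langle\mu,v\omega_s\rangle=\sum_i\langle\lambda,w_i\omega_s-v\omega_s\rangle+\langle v^{-1}\beta,\omega_s\rangle\ge0,$$
so all the inequalities hold. However, if $N\lambda-\gamma$ is a weight of $L(N\lambda)$ with $\gamma\ne0$, then $\gamma$ involves a simple root outside $J$. So $N\mu$ is not even a weight of $L(N\lambda)^{\otimes m}$, and $p\notin\Gamma$. ∎

In particular, the stabilizer hypothesis in Theorem A cannot be dropped.

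### Proof of Corollary C

We use only the following property of the standard embeddings: $V$ is a $W$-stable subspace of the Euclidean space $\tilde V$, and $\Delta^\circ=V\cap\tilde\Delta^\circ$. For $I_2(n)$, the subspace $V$ is the Coxeter plane (see [BBO, §3]). For $H_3$ and $H_4$, see [MP].

A mirror of $\tilde W$ avoids every $w\Delta^\circ$, so it meets $V$ in a mirror of $W$. Let $k(\gamma)$ be the number of mirrors of $\tilde W$ meeting $V$ in $\gamma^\perp$. Then $k$ is $W$-invariant, and
$$\tilde\ell(w)=\sum_{\gamma\in I(w^{-1})}k(\gamma)\qquad(w\in W).\tag{11}$$
So reduced products in $W$ remain reduced in $\tilde W$. By the subword property, the embedding preserves the Bruhat order. Hence $\mathcal P(W)\subset\mathcal P(\tilde W)$.

Conversely, let $(J;w_1,\dots,w_m;v)$ be a maximal Horn datum for $W$. Regard $\omega_s$ as a vector of $\Delta\subset\tilde\Delta$, with stabilizer $\tilde W_{\tilde J}$. The positive roots of $\tilde W_{\tilde J}$ project to positive multiples of roots in $\Phi_J^+$. So $W^J\subset\tilde W^{\tilde J}$ and $\mathcal P(W_J)\subset\mathcal P(\tilde W_{\tilde J})$.

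Balancedness and (11) give $\sum\tilde\ell(w_i)=\tilde\ell(v)$. Therefore $(\tilde J;w_1,\dots,w_m;v)$ is a Horn datum for $\tilde W$, and its structure constant is $1$.

The vector $\omega_s$ is a nonnegative combination of fundamental coweights of $\tilde W$. By Theorem A(b), inequality (1) therefore holds on $\mathcal P(\tilde W)$. By Theorem A(d) for $W$, we conclude that $\mathcal P(\tilde W)\cap V^{m+1}\subset\mathcal P(W)$. ∎
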